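\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linktocpage]{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\VV}{\mathbb V}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bK}{\mathbf K}
\newcommand{\ba}{\mathbf a}
\newcommand{\D}{\mathsf D}
\newcommand{\U}{\mathsf U}
\newcommand{\V}{\mathsf V}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\hU}{\widehat{\mathsf U}}
\newcommand{\hV}{\widehat{\mathsf V}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
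\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cExt}{\mathcal{E}xt}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\uHom}{\underline{\Hom}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmI}{Theorem}
\renewcommand{\thethmI}{\Alph{thmI}}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\numberwithin{equation}{section}

\title[Categorification of the elliptic Hall algebra]{A categorification of the elliptic Hall algebra and of its braid group symmetry}
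\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to an elliptic curve $E$ a rigid monoidal triangulated category which categorifies the whole elliptic Hall algebra, with generic parameters and generic central charges.
The braid group $B_3$ acts on it by monoidal autoequivalences.
There is a $B_3$-invariant t-structure, whose heart contains the modules over the Schur algebras of coherent sheaves on $E$.
As a consequence, the elliptic Hall algebra has a $B_3$-invariant basis on which its generators act with positive coefficients.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
KLR algebras \cite{KL,Ro} categorify one half of a quantum group, and they are convolution algebras built from flags of quiver representations \cite{VV}.
Maksimau and Minets \cite{MM} proposed to use coherent sheaves on a curve instead, and carried this out for torsion sheaves.
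In \cite[\S1.3]{MM} they single out a goal for an elliptic curve $E$: to categorify the elliptic Hall algebra compatibly with the action of the braid group $B_3$ on $D^b(\Coh E)$.
This is the problem we solve here.

Put
\[
\bA=\mathbb Z[q_1^{\pm1},q_2^{\pm1},v]/(v^2-q_1q_2),\qquad \bK=\operatorname{Frac}\bA,\qquad \bZ=\mathbb Z^2.
\]
The elliptic Hall algebra $\cE$ of Burban and Schiffmann \cite{BS} is generated over $\bK$ by elements $u_x$, $x\in\bZ\setminus0$, and central elements $\kappa_x$, $x\in\bZ$.
It is also known as the quantum toroidal algebra of $\mathfrak{gl}_1$ \cite{S2}.
Its positive half $\cE^+$ is the generic spherical Hall algebra of $\Coh E$, and $\cE$ is the Drinfeld double.
The group $B_3$ acts on $\cE$, the Fourier--Mukai transform giving Miki's automorphism \cite{Mi}.
This action rotates the lattice $\bZ$ and does not preserve $\cE^+$, so we have to categorify the double.

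Much is known about the half.
Schiffmann \cite{S1} realized a completion of $\cE^+$ by perverse sheaves, and Yuan \cite{Yu} has extended this to any genus.
Convolution algebras in positive rank were studied for $\mathbb P^1$ in \cite{SVV,SY}; for other approaches see \cite{PS,GN,BLM}.
Beyond the half, Zhao \cite{Zh} categorified the commutator relation in the action of $\cE$ on Hilbert schemes, and Mousaaid and Savage \cite{MS} obtained central reductions of a specialization of $\cE$ from quantum Heisenberg categories.
Neither construction comes with an action of $B_3$.

\subsection{The whole algebra}
We take $E$ to be an ordinary elliptic curve over a finite field, so that $q_1,q_2$ are recorded by the two eigenvalues of Frobenius.
The role of graded vector spaces is played by a category $\V$ of complexes of Frobenius modules, with $K_0(\V)=\bA$.

\begin{thmI}[Theorems \ref{thm:K0} and \ref{thm:rigid}]\label{A}
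There is a $\V$-linear monoidal triangulated category $(\U,*)$ with the following properties.
\begin{enumerate}[(a)]
\item We have an isomorphism of algebras $K_0(\U)\otimes_\bA\bK\simeq\cE$.
\item The action of $B_3$ on $D^b(\Coh E)$ induces an action on $\U$ by monoidal autoequivalences. It lifts the Burban--Schiffmann action on $\cE$.
\item The category $\U$ is rigid. It is generated by invertible objects $\sK_x$ of class $\kappa_x$ and by objects $\theta_x$, $x$ primitive, of class $(v^2-1)u_x$.
\end{enumerate}
\end{thmI}

At the level of algebras, the double is a Hall algebra of $2$-periodic complexes \cite{Br,Go,LP}.
Sheaf-theoretic versions are known for Dynkin quivers \cite{Qin,FLX}.
The stack of periodic complexes depends on the heart $\Coh E$, so $B_3$ does not act on it.
In the spirit of \cite{To}, we use instead the moduli of objects of the $2$-periodic derived category.
This moduli is not algebraic, since there are $\Ext$-groups in all negative degrees, and the usual Hall convolution is undefined.
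We show that it has a canonical renormalization on a $\bZ$-cover.
The deck transformations of this cover give the central elements $\kappa_x$.

\subsection{Schur algebras and simple objects}
Rigidity provides the adjoint functors needed to glue a t-structure, much as for quasi-exceptional sets \cite{Be}.
This brings us back to the algebras of \cite{MM}.

\begin{thmI}[Section \ref{sec:t}]\label{B}
The ind-completion of $\U$ has a $B_3$-invariant t-structure. Let $\cC$ be the category of objects of finite length in its heart.
\begin{enumerate}[(a)]
\item Objects of $\U$ have bounded cohomology lying in $\cC$, and this gives $K_0(\cC)\otimes_\bA\bK\simeq\cE$.
\item The category $\cC$ is monoidal, with right exact product. Multiplication by $\theta_x$ or $\sK_x$ on either side is exact.
\item Finite-dimensional modules over the Schur algebras of $\Coh E$, in all ranks and degrees, form a monoidal Serre subcategory $\cC^+\subset\cC$. Its product is exact, and it categorifies $\cE^+$.
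\end{enumerate}
\end{thmI}

The modules in (c) are graded and carry a Frobenius action, see \S\ref{ss:schur}.
The product cannot be exact on all of $\cC$ (Remark~\ref{rmq:inexact}).

\begin{thmI}[\S\ref{ss:basis}]\label{C}
The simple objects of $\cC$ give a basis $\mathbf B$ of $\cE$ which is permuted by $B_3$.
For $x$ primitive, left and right multiplication by $(v^2-1)u_x$ have matrix coefficients in $\mathbb N[v^{\pm1},(-q_1)^{\pm1}]$.
The same positivity holds for the product of two elements of $\mathbf B\cap g(\cE^+)$, for any $g\in B_3$.
\end{thmI}

\subsection{Future work}
We construct the associativity constraint on the level of $\infty$-categories and prove the pentagon identity, but we do not discuss higher coherences.
We expect the renormalized convolution to exist for other hereditary categories.
It would also be interesting to present the morphisms between products of the $\theta_x$ by diagrams.

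\subsection{Organization of the paper}
Section~\ref{sec:int} sets up integration along certain non-algebraic maps.
We introduce the moduli of periodic complexes in Section~\ref{sec:root}, and its convolution category in Section~\ref{sec:hall}.
In Section~\ref{sec:sph} we define $\U$ and compute its Grothendieck ring.
Rigidity is proved in Section~\ref{sec:rigid}, and Theorems~\ref{B} and~\ref{C} in Section~\ref{sec:t}.

\subsubsection*{Notations}
Schemes are separated and of finite type over $\Fq$.
A \emph{stack} is an Artin stack of finite type with affine diagonal; the only exceptions are the moduli $\Coh_\alpha$ of sheaves of class $\alpha\in\bZ$ and of flags in them, which are exhausted by such.
A \emph{prestack} is a presheaf of spaces on affine schemes.
The class of a sheaf on $E$ is (rank, degree), the classes of nonzero sheaves form $\bZ^+\subset\bZ$, and $\chi$ is the Euler form.

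Let $\kk=\overline{\mathbb Q}_\ell$, and fix $q^{1/2}\in\kk$.
To avoid signs, all $\ell$-adic sheaves carry an auxiliary parity, and traces are supertraces.
We write $\tw{1/2}$ for $[1](1/2)$ followed by the change of parity.
Thus $\tw1=[2](1)$, and the twists $\tw m$, $m\in\frac12\mathbb Z$, commute with everything without signs.

Since $E$ is ordinary, the Frobenius eigenvalues $\sigma_1,\sigma_2$ on $H^1(E)$ are multiplicatively independent.
Let $\V\subset D^b_c(\operatorname{Spec}\Fq)$ be the thick tensor subcategory generated by $\kk\tw{\pm1/2}$ and the lines with eigenvalues $\sigma_i^{\pm1}$.
We have $K_0(\V)=\bA$, where $v=[\kk\tw{-1/2}]$ and $q_i$ corresponds to $\sigma_i$.
We give $\V$ the t-structure in which $\V^{\geq0}$ consists of the complexes of weights $\leq0$.
Its heart $\V^\heartsuit$ consists of the pure complexes of weight $0$, and its simple objects have classes $v^a(-q_1)^b$.
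A hat denotes ind-completion.
For small categories, \emph{generated} means generated under cones, summands and the action of $\V$.

\section{Integration on prestacks}\label{sec:int}

\subsection{Integrals}
For a scheme $S$ let $\D(S)=\Ind D^b_c(S,\kk)$, regarded as a stable $\infty$-category.
For a prestack $\cX$, let $\D(\cX)$ be the limit of the $\D(S)$ over affine $S\to\cX$, along $*$-pullbacks.
On stacks this is a six-functor formalism, see \cite{LZ,HM}.
We write $\int_X$ for the $!$-pushforward from a stack $X$ to the point.
The compact objects of $\D(X)$ form the thick closure of the $!$-pushforwards of constructible complexes from affine schemes.
In particular they are bounded and constructible.

Let $S$ be affine.
The formalism gives a lax symmetric monoidal functor $\D_S$ on correspondences of stacks over $S$.
For a stack $X$ over $S$, the functor $\D_X=\D(X\times_S-)$ is a $\D_S$-module.
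Passing to the limit, we get a module $\D_\cX$ for any prestack $\cX$ over $S$.
A map of prestacks over $S$ is a \emph{$\D$-equivalence} if it induces an isomorphism of these modules.

\begin{defi}
An \emph{integral} along $\cX\to S$ is a map of modules $\D_\cX\to\D_S$.
For a map of prestacks $f:\cX\to\cY$, the $\infty$-category $\Int(f)$ of integrals is the limit of the $\Int(\cX_S\to S)$ over affine $S\to\cY$.
We write $\Int(\cX)$ when $\cY$ is the point.
\end{defi}

Thus an integral is a family of colimit preserving functors $\D(\cX\times_ST)\to\D(T)$ commuting with $*$-pullbacks, $!$-pushforwards and tensor products in $T$.
We will use three formal properties.

\begin{enumerate}[(I1)]
\item A stack $f:X\to S$ is self-dual in correspondences, so $\D_X$ is the free module on the object $X$. By the Yoneda lemma, $A\mapsto f_!(A\otimes-)$ is an equivalence $\D(X)\simeq\Int(f)$.
\item Integrals can be base changed and composed. If $\cX$ is $\D$-equivalent to a stack, then $\D_{\cX\times_S\cX'}=\D_\cX\otimes\D_{\cX'}$ for every $\cX'$. In this case an integral along $\cX$ commutes with an integral along $\cX'$, both composites being their tensor product.
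\item Let $j$ be an open subprestack of $\cX$, and $i$ its complement. Precomposition with $j^*,i^*$ gives fully faithful functors $j_!,i_*$ into $\Int(\cX)$. Precomposition with $j_!,i_*$ gives functors $j^*,i^*$ back. We have $j_!\dashv j^*$, $i^*\dashv i_*$, and the triangle $j_!j^*\to1\to i_*i^*$.
\end{enumerate}
Given a stack $X$, a map $s:X\to\cX$ and $A\in\D(X)$, we put
\[
[X,A]=\int_XA\otimes s^*(-)\in\Int(\cX).
\]

\subsection{Charts}
Call $\cX\to\cY$ \emph{soft} if $\cX(T)\to\cX(T_0)\times_{\cY(T_0)}\cY(T)$ is surjective on $\pi_0$ for every closed embedding $T_0\subset T$ of affine schemes, including $T_0=\emptyset$.
Soft maps are stable under composition and base change.
A soft map $u:Z'\to Z$ of affine schemes is a retract of some $\mathbb A^r_Z\to Z$.
Hence it is smooth with connected fibres, and the trace $u_!u^*\tw{\dim u}\to1$ is an isomorphism.

A \emph{chart} of $\cX\to S$ is a soft map $\rho:Z\to\cX$ from an affine scheme.
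It defines an integral $\phi_Z=z_!\rho^*$, where $z:Z\to S$.

For a possibly unbounded complex $V$ of vector bundles on $S$, let $\VV(V)$ be the prestack sending $T$ to the space attached to $\tau_{\leq0}(V\otimes\cO_T)$.
Let $Z^i(V)\subset V^i$ be the scheme of cocycles.

\begin{lm}\label{lm:linear}
Let $V'\subset V$ be a termwise split subcomplex.
\begin{enumerate}[(a)]
\item If $V/V'$ lies in degrees $\leq-1$, then $\VV(V')\to\VV(V)$ is soft, and its base change to any affine scheme has a chart. In particular, $Z^0(V)$ is a chart of $\VV(V)$.
\item If $V/V'$ lies in degrees $\leq-2$, then every base change of this map is a $\D$-equivalence.
\end{enumerate}
\end{lm}
\begin{proof}
Put $W=(V/V')[-1]$.
Since $H^1(W\otimes\cO_T)=0$, the base change to an affine $T$ is isomorphic to $\VV(W)_T$.
Its $\pi_0$ is the right exact functor $H^0(W\otimes-)$, which proves softness.
Taking for $V'$ the stupid truncation in degrees $\geq0$ shows that $Z^0(V)$ is a chart, and this applies to $W$ as well.
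In (b), the Dold--Kan construction presents $\VV(W)$ as the realization of a simplicial vector bundle $W_\bullet$ with $W_0=0$.
Pullback to a vector bundle is fully faithful, so $\lim\D(W_\bullet\times_ST)=\D(T)$.
\end{proof}

\subsection{Orientations}
We call $f:\cX\to\cY$ \emph{admissible} if the following hold for each affine $S\to\cY$.
\begin{enumerate}[(i)]
\item There is a chart $Z$ of $\cX_S$ which factors through a $\D$-equivalence $[Z/G]\to\cX_S$. Here $Z\to S$ has a section and connected fibres, and the group $G$ is an iterated extension of vector bundles.
\item Any two charts of $\cX_S$ receive soft maps over $\cX_S$ from a third.
\end{enumerate}
By (i) and (I1), the automorphism space of $\phi_Z$ is the discrete group of locally constant functions $S\to\kk^\times$.
By (ii), trace maps identify the integrals of any two charts up to a twist.

This identification is independent of choices.
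Indeed, for a geometric point $s$ of $S$, the top cohomology of $\phi_Z(\kk)_s=R\Gamma_c(Z_s,\kk)$ has a nonzero functional, the sum of the traces over the reduced components of maximal dimension.
Traces along soft maps preserve this functional, and it fixes the scalar.

A \emph{dimension function} for $f$ is a $\frac12\mathbb Z$-valued function $n$ on the geometric points of $\cY$ such that $\dim Z_s-n(s)$ is locally constant on $S$, for all $S$ and $Z$.
An \emph{orientation} of dimension $n$ of $\phi\in\Int(f)$ is a system of isomorphisms
\[
\phi_S\simeq\phi_Z\tw{\dim Z_s-n(s)},
\]
compatible with the identifications above and with base change in $S$.

\begin{prop}\label{prop:orient}
\begin{enumerate}[(a)]
\item An admissible map has an oriented integral of any given dimension, unique up to a contractible space of choices.
\item If $f$, $g$ and $gf$ are admissible, a composite of oriented integrals along $f$ and $g$ is canonically oriented. This is associative.
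\end{enumerate}
\end{prop}
\begin{proof}
Over each affine $S$, oriented integrals of the given dimension exist, are all isomorphic, and have contractible automorphism spaces.
So they form a contractible space, and the limit over $S$ is contractible.

For (b), write $g:\cY\to\cY'$ and fix $S\to\cY'$.
Take a chart $Z_1$ of $\cY_S$ and a chart $Z_2$ of $\cX_{Z_1}$.
Then $Z_2$ is a chart of $\cX_S$, and the orientations identify the composite with a twist of $\phi_{Z_2}$.
This is compatible with soft maps $Z_2'\to Z_2$.
It is compatible with soft maps $Z_1'\to Z_1$ on taking $Z_2'=Z_2\times_{Z_1}Z_1'$.
By (ii), it is independent of the two charts.
Associativity follows by using a tower of three charts.
\end{proof}

\section{Periodic complexes on an elliptic curve}\label{sec:root}

\subsection{The root category in families}
Let $\Pi$ be the algebra whose modules are $2$-periodic complexes $(d^i:M^i\to M^{i+1})_{i\in\mathbb Z/2}$.
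It is a four-dimensional Frobenius algebra.
For $S$ affine, let $\cN(S)$ be the $\infty$-category of $\Pi$-modules in $\operatorname{Perf}(E_S)$.
Let $\cI(S)\subset\cN(S)$ consist of the objects which are perfect over $\cO\otimes\Pi$, and put
\[
\cR(S)=\cN(S)/\cI(S).
\]
A \emph{strict complex} is a $2$-periodic complex of $S$-flat coherent sheaves on $E_S$.
For a sheaf $F$, let $J_F^i\in\cI(S)$ be the strict complex with both terms equal to $F$, in which the differential arriving in degree $i$ is the identity.

The spherical twists in $\cO$ and in the skyscraper at the origin satisfy the braid relation \cite{ST}.
An invertible Fourier--Mukai kernel has only scalar automorphisms and no negative self-extensions.
So the only obstruction to a coherent action of $B_3$ on $\operatorname{Perf}(E)$ lies in $H^3(B_3,\Fq^\times)$, which is zero.
We fix such an action.
It induces actions on $\cN(S)$, $\cI(S)$ and $\cR(S)$, naturally in $S$.

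Call a sequence $M_1,\dots,M_r$ of strict complexes \emph{spread} if all terms are vector bundles and $H^1(E_S,\mathcal Hom(M_i^a,M_j^b))=0$ for $i<j$ and all $a,b$.

\begin{lm}\label{lm:hom}
\begin{enumerate}[(a)]
\item For strict $N,M$, the map $\RHom_\cN(N,M)\to\RHom_\cR(N,M)$ is represented, compatibly with base change, by a termwise split inclusion $V_+\subset V$ of complexes of vector bundles on $S$. Here $V_+$ lies in degrees $\geq0$, and $V/V_+$ in degrees $\leq0$. If $N,M$ is spread, $V/V_+$ can be taken in degrees $\leq-1$.
\item Every finite sequence of objects of $\cR(S)$ is represented by a spread sequence.
\item A fibrewise quasi-isomorphism of strict complexes is invertible in $\cR(S)$.
\end{enumerate}
\end{lm}
\begin{proof}
There is a functorial exact sequence
\begin{equation}\label{eq:per}
0\to N^\dagger\to J^1_{N^0}\oplus J^0_{N^1}\to N\to0,
\end{equation}
where $N^\dagger$ is $N$ with the degrees exchanged and the differential negated.
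Using it twice gives a natural map $1\to[2]$ on $\cN(S)$ with cones in $\cI(S)$.
For $P\in\cI(S)$ the complex $\RHom_\cN(P,M)$ is bounded.
Therefore $\RHom_\cR(N,M)=\operatorname{colim}_k\RHom_\cN(N,M[2k])$.
By \eqref{eq:per}, this complex has a filtration with pieces
\[
\bigl(\RHom(N^0,M^k)\oplus\RHom(N^1,M^{k+1})\bigr)[-k],\qquad k\in\mathbb Z,
\]
and $\RHom_\cN(N,M)$ is the part with $k\geq0$.
The $k$-th piece is perfect of amplitude $[k,k+1]$, and of amplitude $[k,k]$ in the spread case.
This gives (a).

Any object of $\cN(S)$ has a bounded above resolution by sums of objects $J^i_{\cO(-k)}$ with $k\geq m$, for any prescribed $m$.
A high syzygy of suitable parity is isomorphic to this object in $\cR(S)$, and its terms are subbundles of sums of such $\cO(-k)$.
Choosing $M_r,M_{r-1},\dots$ in turn with $m$ large gives (b).

For (c), the periodic mapping cone is fibrewise acyclic.
Its high syzygies are fibrewise acyclic complexes of vector bundles, hence are locally projective over $\cO\otimes\Pi$.
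\end{proof}

\subsection{Framings}
We use the same letter for a complex of sheaves and for its class in $\bZ$.
For $M\in\cN(S)$ put $\widehat M=M^0-M^1$.
An object $P\in\cI(S)$ has two additive, locally constant invariants $b^0,b^1\in\bZ$.
They are the classes of its derived tensor products with the two simple $\Pi$-modules, numbered so that $b^i(J^i_F)=F$.
Over a field we have $P^0=P^1=b^0+b^1$, and
\begin{equation}\label{eq:euler}
\chi(P,N)=\chi(b^0,N^1)+\chi(b^1,N^0),\qquad \chi(N,P)=\chi(N^0,b^0)+\chi(N^1,b^1).
\end{equation}
It suffices to check this for $N$ concentrated in one degree, where it follows from adjunction and the Frobenius property of $\Pi$.

For $N,M$ in $\cN$ over a field, put $\beta(N,M)=\chi(N^0,M^0)+\chi(N^1,M^1)$ and
\[
n(N,M)=\tfrac12\beta(N,M)-\sum_{i\leq1}(-1)^i\dim\Ext^i_\cN-\sum_{i\geq2}(-1)^i\bigl(\dim\Ext^i_\cN-\dim\Ext^i_\cR\bigr),
\]
where all $\Ext$-groups are from $N$ to $M$.
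The sums are finite by Lemma~\ref{lm:hom}(a).
For strict complexes, $n=\frac12\beta+\dim\Ext^1_\cN-\dim\Hom_\cN$.
Given a triangle $P\to M'\to M$ with $P\in\cI$, put $[M':M]=b^0(P)-b^1(P)$.
By \eqref{eq:euler},
\begin{equation}\label{eq:change}
\begin{aligned}
n(M',N)-n(M,N)&=\tfrac12\chi([M':M],\widehat N),\\
n(N,M')-n(N,M)&=-\tfrac12\chi(\widehat N,[M':M]).
\end{aligned}
\end{equation}
If $M,M'\in\cN(S)$ are isomorphic in $\cR(S)$, we define the locally constant function $[M':M]$ by adding along a zigzag.
Since $\chi$ is nondegenerate, \eqref{eq:change} shows that it is independent of the zigzag.

\begin{defi}
A \emph{framing} of $X\in\cR(S)$ is a pair $(M,\nu)$, where $M\in\cN(S)$ is a lift of $X$ and $\nu:S\to\bZ$ is locally constant.
We identify $(M',\nu)$ with $(M,\nu+[M':M])$.
We denote by $\cM$ the prestack of framed objects.
\end{defi}

Every triangle in $\cR(S)$ lifts to a triangle $M\to L\to N$ in $\cN(S)$.
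Framings $(N,\nu)$ and $(M,\nu')$ induce the framing $(L,\nu+\nu')$.
This is independent of the lift, because two lifts are joined by a zigzag of maps of triangles with cones in $\cI(S)$, and $b^0,b^1$ are additive.
For $X=(N,\nu)$ and $Y=(M,\nu')$, put
\begin{align*}
n(X,Y)&=n(N,M)+\tfrac12\chi(\nu,\widehat M)-\tfrac12\chi(\widehat N,\nu'),\\
w&=\tfrac12\beta(N,M)+\tfrac12\chi(\nu,\widehat M)-\tfrac12\chi(\widehat N,\nu').
\end{align*}
The number $w$ depends on the lifts, and is biadditive.
By \eqref{eq:change}, $n(X,Y)$ is a well-defined function on the points of $\cM^2$.
It is upper semicontinuous by Lemma~\ref{lm:hom}.
Neither framings nor $n$ refer to a heart.
So $B_3$ acts on $\cM$, through $SL_2(\mathbb Z)$ on $\nu$, and preserves $n$.

\subsection{Strata}
Over a field, a framed object has cohomology sheaves $H^0,H^1$.
We regard $H=H^0\oplus H^1$ as a strict complex with zero differential.
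The next lemma shows in particular that the object has the form $(H,\nu)$.
For $h\in\bZ^2$, let $\cM_{h,\nu}\subset\cM$ be the locus where $H$ has class $h$ and the framing is $\nu$.

\begin{lm}\label{lm:formal}
The map $s:\Coh_{h^0}\times\Coh_{h^1}\to\cM_{h,\nu}$ is a $\D$-equivalence over the point.
\end{lm}
\begin{proof}
Let $M$ be a strict complex over a reduced affine $S$, with fibrewise cohomology of constant class.
Then the kernels, images and cohomology of $d$ are flat.
Choose $P^0=\cO(-m)^{\oplus r}\to\ker d^0$ surjecting onto $H^0$, and put $P^1=\ker(P^0\to H^0)$.
For $m\gg0$ we have $\Ext^1(P^1,\ker d^1)=0$, so $P^1\to\im d^1$ lifts to $M^1$.
Doing the same for $H^1$, we get fibrewise quasi-isomorphisms from one strict complex to both $M$ and $H$.
Hence $M\simeq H$ in $\cR(S)$.

As $\D$ does not see nilpotents, we may replace $\cM_{h,\nu}$ by the essential image of $s$.
Taking cohomology sheaves is a functor on $\cR(S)$, and it defines a retraction $r$ of this image with $rs=1$.
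The fibre of $s$ over $H$ is the space of endomorphisms of $H$ in $\cR$ which induce the identity on cohomology.
It is $\mathbb A^1$-contractible by scaling.
So $s^*$ is fully faithful, also after multiplying by any stack.
Since $s^*r^*=1$, it is an equivalence.
\end{proof}

Apply \eqref{eq:change} with $N=\cO(-m)$, $m\gg0$, placed in degree $0$.
For a strict complex $L$ over a field, this gives
\begin{equation}\label{eq:index}
[L:H(L)]=\im d^1-\im d^0.
\end{equation}

The \emph{type} $\lambda$ of $(H,\nu)$ consists of $\nu$ and the Harder--Narasimhan types of $H^0$ and $H^1$.
Write the classes of the semistable factors of $H^0$ and $H^1$ as $n_ix_i$, with $x_i$ primitive.
By Atiyah's classification, the stack of semistable sheaves of class $nx$ is isomorphic to the stack $\cT_n$ of torsion sheaves of length $n$.
Put $\cT_\lambda=\prod_i\cT_{n_i}$.
Harder--Narasimhan filtrations on $E$ split, so the Harder--Narasimhan stratum is a neutral gerbe over $\cT_\lambda$ with connected unipotent band.
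By Lemma~\ref{lm:formal}, direct sum gives a $\D$-equivalence from $\cT_\lambda$ to the locus $\cM_\lambda$ of objects of type $\lambda$.
The group $B_3$ takes semistable sheaves to shifts of semistable sheaves.
It therefore permutes the types, compatibly with these equivalences.

Let $\leq$ be the preorder generated by declaring $\mu\leq\lambda$ when, in some family, an object of type $\mu$ specializes to one of type $\lambda$.
We denote by $o$ the type of the zero object with $\nu=0$.

\begin{lm}\label{lm:finite}
The relation $\leq$ is a partial order, and each set $\{\mu:\mu\leq\lambda\}$ is finite.
For a lower set $\Omega$ of types, the union $\cM_\Omega$ of its strata is open.
\end{lm}
\begin{proof}
In a family the type is constructible, by generic flatness; this gives the last claim.
We have $H^i=\operatorname{coker}d^0+\operatorname{coker}d^1-M^{i+1}$ in $\bZ$.
So the class of $H^i$ is upper semicontinuous for the lexicographic order.
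Where it is constant, $\nu$ is locally constant and the Harder--Narasimhan polygons are semicontinuous.
Hence $\leq$ is antisymmetric.

Let $F$ be a line bundle, placed in degree $0$ or $1$, with $\nu=0$.
The corresponding values of $n(F,(H,\nu))$ are
\[
\dim\Hom(F,H^1)-\tfrac12\chi(F,H^0+\nu),\qquad \dim\Hom(F,H^0)-\tfrac12\chi(F,H^1-\nu).
\]
Take the minimum of each over all $F$ of a fixed degree.
We get two upper semicontinuous functions which depend only on the type.
Their sum is $\frac12\sum_in_i|\chi(F,x_i)|$.
Upper bounds on these functions for $\deg F=0$ and $\deg F=1$ leave finitely many choices for the classes $n_ix_i$, and then for $\nu$.
\end{proof}

\section{The Hall category}\label{sec:hall}

\subsection{Convolution}
Let $\cM_r$ be the prestack of $r$-step filtered objects of $\cR$ with framed graded pieces.
We have maps
\[
\cM^r\xleftarrow{\ \mathsf q_r\ }\cM_r\xrightarrow{\ \mathsf p_r\ }\cM,
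\]
taking the graded pieces (the quotient comes first) and the total object.
Each bracketing of $r$ letters factors $\mathsf q_r$ into base changes of $\mathsf q_2$.
This is the $2$-Segal property of the Waldhausen construction \cite{DK}.
For strict complexes $M_1,\dots,M_r$ over $S$, let $\cExt(M_1,\dots,M_r)$ be the stack of filtered strict complexes with these graded pieces.

\begin{lm}
The maps $\mathsf q_r$ are admissible, and $n$ is a dimension function for $\mathsf q_2$.
\end{lm}
\begin{proof}
Over strict $N,M$, the fibre of $\mathsf q_2$ is $\VV(V[1])$, and
\[
\cExt(N,M)=\VV(V_+[1])=[Z^1(V_+)/V_+^0].
\]
By Lemmas~\ref{lm:linear} and~\ref{lm:hom}, $Z^1(V_+)$ is a chart. We have
\begin{equation}\label{eq:dim}
\dim Z^1(V_+)_s-n(s)=\operatorname{rk}V_+^0-w,
\end{equation}
which is locally constant.

For general $r$, represent $S\to\cM^r$ by a spread sequence.
Then $\cExt(M_1,\dots,M_r)=[Z/G]$.
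Here $Z$ is the scheme of strictly triangular odd endomorphisms $\gamma$ of $\bigoplus M_i$ with $(d+\gamma)^2=0$, and $G$ is the group of unitriangular even automorphisms.
A $\Gm$-action contracts $Z$ to $S$.
By induction on $r$ and Lemma~\ref{lm:linear}(b), the map $[Z/G]\to(\cM_r)_S$ is a $\D$-equivalence.
Likewise, $Z\to(\cM_r)_S$ is a composite of base changes of maps as in Lemma~\ref{lm:linear}(a).
So it is a chart, and its fibre product with any other chart $Z'$ has a chart $Z'_1$.
Two charts $Z',Z''$ receive soft maps from $Z'_1\times_ZZ''_1$.
\end{proof}

Let $\phi$ be the oriented integral of dimension $n$ along $\mathsf q_2$, and put $\delta=\phi\circ\mathsf p_2^*:\D_\cM\to\D_{\cM^2}$.
On $\sH=\Int(\cM)$ we define
\[
G*G'=(G\boxtimes G')\circ\delta,
\]
where $G\boxtimes G'$ is the composite integral along $\cM^2\to\cM\to\operatorname{pt}$.

\begin{prop}\label{prop:hall}
The product $*$ makes the homotopy category of $\sH$ monoidal, and $B_3$ acts on it by monoidal autoequivalences.
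If stacks $X,Y$ carry framed strict complexes $N,M$, then
\begin{equation}\label{eq:product}
[X,A]*[Y,B]\simeq[\cExt(N,M),A\boxtimes B]\tw{-w},
\end{equation}
naturally in $A$ and $B$.
For three such objects, the associativity constraint comes from the stack of three-step filtrations.
\end{prop}
\begin{proof}
By \eqref{eq:dim}, the $!$-pushforward from $\cExt(N,M)$ twisted by $\tw{-w}$ is an oriented integral of dimension $n$.
So it is the base change of $\phi$, which gives \eqref{eq:product}.

A bracketing of $r$ letters gives a composite integral along $\mathsf q_r$, and the corresponding iterate of $\delta$ is this integral composed with $\mathsf p_r^*$.
The integral is oriented by Proposition~\ref{prop:orient}(b).
Over strict complexes, it is the $!$-pushforward from $\cExt(M_1,\dots,M_r)$ twisted by $\tw{-\sum_{i<j}w(M_i,M_j)}$, since $w$ is biadditive.
Hence its dimension does not depend on the bracketing.
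By Proposition~\ref{prop:orient}(a), any two of these integrals are related by a unique oriented isomorphism.
For $r=3$ this gives the coassociativity of $\delta$, and uniqueness for $r=4$ is the pentagon identity.
By (I2), an object of $\sH$ applied in one variable commutes with $\delta$ applied in another.
So we obtain an associativity constraint for $*$ which satisfies the pentagon identity.

The unit $\mathbf 1$ is evaluation at the point $o$.
Over $\{o\}\times\cM$ and $\cM\times\{o\}$, the map $\mathsf q_2$ is an isomorphism and $w=0$, which gives the unit constraints.
Finally, $B_3$ acts on all $\cM_r$ and preserves charts and the function $n$.
So it preserves $\phi$ up to a unique oriented isomorphism.
The remaining compatibilities are equalities of oriented isomorphisms, and hold by uniqueness.
\end{proof}

Let $\sK_\nu$ be evaluation at the zero object with framing $\nu$.
Multiplication by $\sK_\nu$ translates the framing, up to a twist, and $\sK_\nu*\sK_{\nu'}=\sK_{\nu+\nu'}$.

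\subsection{Components}
Put $\nabla_\lambda A=[\cT_\lambda,A]$ for $A\in\D(\cT_\lambda)$.
By (I1) and (I3), the functor $\nabla_\lambda$ is fully faithful, and every $G\in\sH$ has \emph{components} $G_\lambda\in\D(\cT_\lambda)$.
For a finite lower set $\Omega$, an object of $\Int(\cM_\Omega)\subset\sH$ has a functorial filtration with pieces $\nabla_\lambda G_\lambda$, and these pieces are semiorthogonal.
The component of $[X,A]$ at $\lambda$ is the $!$-pushforward of $A$ from the reduced preimage of $\cM_\lambda$ in $X$ to $\cT_\lambda$.

Fix three types $\lambda,\mu,\eta$.
Consider exact hexagons of sheaves
\[
M^0\to H^0\to N^0\to M^1\to H^1\to N^1\to M^0,
\]
with successive images $Q^0,P^0,I^1,Q^1,P^1,I^0$.
We require the classes of $N$, $M$, $H$ to be those of $\lambda,\mu,\eta$, and $I^0-I^1=\nu_\eta-\nu_\lambda-\nu_\mu$.
This determines the classes of all six images.
Let $\cY$ be the moduli of the six images together with an extension for each adjacent pair.
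Let $y_1,y_2,y_3$ be the maps remembering $N,M,H$.
We regard complexes on $\cT_\lambda$ as complexes on $\Coh\times\Coh$ by $!$-pushforward.
We write $\ind$ and $\res$ for the usual Hall induction and restriction on $\Coh$, both defined by $*$-pullback and $!$-pushforward.

\begin{lm}\label{lm:hexagon}
Up to a twist $\tw m$, the component $(\nabla_\lambda A*\nabla_\mu B)_\eta$ is the pullback to $\cT_\eta$ of
\begin{equation}\label{eq:hexagon}
y_{3!}(y_1^*A\otimes y_2^*B)=(\ind\boxtimes\ind)\int_{I^0,I^1}(\res\boxtimes\res)A\otimes(\res\boxtimes\res)B.
\end{equation}
The analogous equalities hold after cyclically permuting $y_1,y_2,y_3$.
\end{lm}
\begin{proof}
Use \eqref{eq:product} with $N,M$ having zero differentials.
An extension $L$ of $N$ by $M$ consists of extensions $L^i$ of $N^i$ by $M^i$ and arbitrary maps $f^i:N^i\to M^{i+1}$.
Put $P^i=\ker f^i$, $I^{i+1}=\im f^i$ and $Q^i=M^i/I^i$.
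Then $H^i(L)$ is the image of $L^i$ under
\[
\cExt(N^i,M^i)\to\cExt(P^i,M^i)\to\cExt(P^i,Q^i).
\]
As $\Coh E$ is hereditary, both maps are torsors under vector bundle stacks of constant rank.
They only contribute a twist.
The condition on $I^0-I^1$ is \eqref{eq:index}.
The equality \eqref{eq:hexagon} and its rotations are base change.
\end{proof}

\section{Spherical objects}\label{sec:sph}

\subsection{The elliptic Hall algebra}
We recall what we need about $\cE$.
Its presentation is given in \cite[\S6]{BS} and in \cite[\S1.1]{SV}, where the generators are rescaled.

For $m\geq1$, specialize $q_i$ to $\sigma_i^m$ and $v$ to $q^{m/2}$.
Let $\mathbf D_m$ be the vector space with basis the isomorphism classes in $\cM(\mathbb F_{q^m})$.
Define a product, on strict representatives, by
\begin{equation}\label{eq:LP}
[N,\nu]\,[M,\nu']=\frac{v^{2w}}{|\Hom_\cN(N,M)|}\sum_{\xi\in\Ext^1_\cN(N,M)}[L_\xi,\nu+\nu'].
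\end{equation}
This is the twisted semi-derived Hall algebra of \cite{LP}, in which $J^0_F$ and $J^1_F$ are made mutually inverse and dependent only on the class of $F$ in $\bZ$.
By the main theorem of \cite{LP}, it is the reduced Drinfeld double of the Hall algebra of $E$ over $\mathbb F_{q^m}$.
For primitive $x\in\bZ^+$, let $1_{\pm nx}\in\mathbf D_m$ be the sum of $[F]/|\operatorname{Aut}F|$ over semistable $F$ of class $nx$, placed in degree $0$ for the sign $+$ and in degree $1$ for the sign $-$.
The following facts are from \cite[\S\S4--6]{BS}.

\begin{enumerate}[(H1)]
\item The algebra $\cE$ is spanned by the monomials $u_{x_1}\cdots u_{x_r}u_{-y_1}\cdots u_{-y_s}\kappa_\nu$, where $(x_i)$ and $(y_j)$ are sequences in $\bZ^+$ of weakly increasing slopes. Generators on the same ray commute. The subalgebra $\cE^+$ generated by the $u_x$, $x\in\bZ^+$, is spanned by the monomials with $s=0$, $\nu=0$.
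\item The specialized defining relations of $\cE$ hold in $\mathbf D_m$, if $\kappa_\nu=[0,\nu]$ and, for $x$ primitive,
\begin{equation}\label{eq:exp}
1+\sum_{n\geq1}1_{nx}z^n=\exp\sum_{n\geq1}\frac{v-v^{-1}}{v^n-v^{-n}}\,u_{nx}z^n.
\end{equation}
\item Let $x\in\bZ^+$, and suppose that $g\in B_3$ takes semistable sheaves of class $x$ into $(\Coh E)[k]$. Then $g(u_{\pm x})=u_{\pm gx}\kappa_{\pm gx}^k$. Moreover $g(\kappa_\nu)=\kappa_{g\nu}$.
\end{enumerate}

\subsection{Springer sheaves}
For a sequence $\ba$ in $\bZ^+$ with sum $\alpha$, let $\mathcal F_\ba\to\Coh_\alpha$ be the proper map from the smooth moduli of flags of type $\ba$.
The direct image $L_\ba$ of the constant sheaf is pure of weight $0$.
We have the usual Mackey formula, see \cite{S1}: locally on the base,
\begin{equation}\label{eq:mackey}
\res L_\ba\text{ is a finite extension of complexes }L_{\ba'}\boxtimes L_{\ba''}\tw m,\qquad \ba'+\ba''=\ba.
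\end{equation}
It is obtained by stratifying according to the classes of the intersections of the flag with the subsheaf.

Let $\Sigma_\lambda$ be the Springer sheaf on $\cT_\lambda$, the direct image from the stack of complete flags.
The map is small, so $\Sigma_\lambda$ is perverse and self-dual.
Its simple summands $\Sigma_\lambda^\rho$ are indexed by the irreducible representations of $\mathfrak S_\lambda=\prod_i\mathfrak S_{n_i}$.
The algebra $\Ext^*(\Sigma_\lambda,\Sigma_\lambda)$, computed over $\overline{\mathbb F}_q$, is a tensor product of $\ell$-adic versions of the curve KLR algebras of \cite{MM}.

\begin{defi}
A bounded above complex on $\cT_\lambda$ with constructible cohomology is \emph{spherical} if each constituent of its perverse cohomology is some $\Sigma_\lambda^\rho$ tensored with a line in $\V$.
A complex on a product of stacks $\Coh_\alpha$ is spherical if its pullback to every $\cT_\lambda$ is.
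We denote by $\U_\lambda$ the category of compact spherical objects of $\D(\cT_\lambda)$.
\end{defi}

The family of skyscrapers $\cO_p$, $p\in E$, defines a $\Gm$-torsor $\pi:E\to\cT_1=E\times B\Gm$.
For each primitive $x\in\bZ^+$, choose an element of $B_3$ which takes this family to a universal family of stable sheaves of class $x$; for $x=(0,1)$ take the identity.
Placing the family in degree $0$, respectively $1$, with $\nu=0$, we get objects
\[
\theta_x=[E,\kk],\qquad\theta_{-x}=[E,\kk]
\]
of $\sH$.
Let $\Theta_\lambda\in\D(\cT_\lambda)$ be obtained by inducing $\pi_!\kk\boxtimes\dots\boxtimes\pi_!\kk$ on each factor $\cT_{n_i}$.

\begin{lm}\label{lm:springer}
\begin{enumerate}[(a)]
\item $\Theta_\lambda$ is the total fibre of a cube with vertices of the form $\Sigma_\lambda\tw{m}$. The sheaf $\Sigma_\lambda$ is a filtered colimit of finite extensions of objects $\Theta_\lambda\tw m$.
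\item We have $\int\Theta_\lambda\otimes\Sigma_\lambda\in\V^\heartsuit$ and $\int\Sigma_\lambda\otimes\Sigma_\lambda\in\hV^\heartsuit$. The latter has finite-dimensional cohomology in each degree.
\item $\U_\lambda$ is generated by $\Theta_\lambda$, and $\hU_\lambda\subset\D(\cT_\lambda)$ contains all bounded spherical complexes.
\item $K_0(\U_\lambda)\otimes_\bA\bK$ is canonically the vector space with basis $[\Sigma_\lambda^\rho]$.
\end{enumerate}
\end{lm}
\begin{proof}
The object $\pi_!\kk$ is the fibre of the Chern class $c:\kk\tw{-1}\to\kk$.
The colimit of the $\kk\tw k$ along $c$ is zero, since $\pi^*c=0$.
So $\kk$ is the colimit of the fibres of $c^k:\kk\to\kk\tw k$.
Inducing gives (a).

By \eqref{eq:mackey}, the restriction of the Springer sheaf from $\cT_n$ to $\cT_1^n$ is an extension of $n!$ constant sheaves.
So $\int\Theta\otimes\Sigma$ and $\int\Sigma\otimes\Sigma$ are extensions of copies of $R\Gamma(E^n)$ and $R\Gamma_c(\cT_1^n)$ respectively.
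This gives (b).

The object $\Theta_\lambda$ is compact, and it is spherical by (a).
Also by (a), every bounded spherical complex lies in the localizing subcategory generated by $\V\otimes\Theta_\lambda$.
A compact object of this subcategory lies in the thick closure of the generators, which gives (c).

Write $\cT_\lambda=[Q/G]$ with $G=\prod GL_{n_i}$, and let $\varpi:Q\to\cT_\lambda$ be the projection.
The functor $-\otimes\varpi_!\kk$ takes bounded spherical complexes to $\U_\lambda$.
Its composites with the inclusion, in either order, act on Grothendieck groups by the nonzero element $[R\Gamma_c(G)]\in\bA$.
This gives (d).
\end{proof}

\subsection{Flag sheaves}
Part (a) below is essentially due to Schiffmann \cite{S1}.

\begin{prop}\label{prop:flag}
\begin{enumerate}[(a)]
\item The pullback of $L_\ba$ to any $\cT_\lambda$ is spherical and pure of weight $0$.
\item On an open finite union of strata in $\Coh_\alpha$, the bounded spherical complexes are generated by finitely many of the $L_\ba$.
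\item The functors $\ind$ and $\res$, applied in any of the variables, preserve spherical complexes.
\end{enumerate}
\end{prop}
\begin{proof}
Up to a twist, pullback to $\cT_\lambda$ is iterated $\res$ followed by restriction to the semistable loci.
By \eqref{eq:mackey}, it suffices to prove (a) for the restriction $L$ of $L_\ba$ to the semistable locus.
This locus is open, so $L$ is pure.

Stratify $\mathcal F_\ba$ by the Harder--Narasimhan types of the graded pieces.
This writes the trace function of $L$ as the semistable part of a finite combination of products of elements $1_{nx}$, and the expression is the same for all $m$.
Straighten it by (H1) and (H2).
Ordered monomials with more than one slope vanish on semistable sheaves.
We obtain $c,c_\rho\in\bA$ with $c\neq0$ such that $c[L]$ and $\sum c_\rho[\Sigma^\rho]$ have the same trace functions over every $\mathbb F_{q^m}$.
Hence they are equal in the Grothendieck group of ordinary $\ell$-adic sheaves \cite[1.1.2]{La}, where $v$ acts as the line with eigenvalue $q^{1/2}$.
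This group is a free $\bA$-module, because twisting by a non-root of unity fixes no simple perverse sheaf.
By purity there is no cancellation in $[L]$.
So the constituents of $L$ are twists of the $\Sigma^\rho$ by eigenvalues in $\sigma_1^{\mathbb Z}(q^{1/2})^{\mathbb Z}$.
The same holds for the other square root of $q$.
Thus the eigenvalues lie in $\sigma_1^{\mathbb Z}\sigma_2^{\mathbb Z}$, and (a) follows.

For a Harder--Narasimhan type $\lambda$, let $\ba$ list the primitive steps of its polygon.
Then $L_\ba$ is supported on strata whose polygons lie on or above that of $\lambda$, and its pullback to $\cT_\lambda$ is $\Sigma_\lambda$.
Descending induction on the polygon gives (b).

The value of $\ind$ or $\res$ on an open substack of finite type depends only on the restriction of the argument to an open substack of finite type.
There these functors have finite amplitude.
By (b) and the K\"unneth formula, it suffices to check (c) on flag sheaves.
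An induction of flag sheaves is a flag sheaf, and for $\res$ we use \eqref{eq:mackey}.
\end{proof}

\subsection{The category $\U$}
\begin{defi}
Let $\U\subset\sH$ consist of the objects which lie in $\Int(\cM_\Omega)$ for a finite lower set $\Omega$ and satisfy $G_\lambda\in\U_\lambda$ for all $\lambda$.
\end{defi}

By Lemma~\ref{lm:finite}, these are the finite extensions of objects $\nabla_\lambda A$ with $A\in\U_\lambda$.
By semiorthogonality, $K_0(\U)=\bigoplus_\lambda K_0(\U_\lambda)$.

\begin{prop}\label{prop:U}
$\U$ is a $B_3$-stable monoidal subcategory of $\sH$.
It is generated by the products of the objects $\theta_x$ and $\sK_\nu$.
\end{prop}
\begin{proof}
The group $B_3$ permutes the strata and their Springer sheaves, so it preserves $\U$.

Let $A\in\U_\lambda$ and $B\in\U_\mu$.
The objects $\nabla_\lambda A$ and $\nabla_\mu B$ lie in the thick closure of the objects $[S,C]$, with $S$ affine and $C$ constructible.
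Using a chart, we see that a product of two objects $[S,C]$ has the same form.
So $\nabla_\lambda A*\nabla_\mu B$ lives on a finite lower set and has compact components.
It remains to see that \eqref{eq:hexagon} is spherical.
The functors $\res$ and $\ind$ preserve spherical complexes.
Only finitely many strata of $I^0,I^1$ contribute to the integral.
On each of them, integrating a tensor product of two Springer sheaves gives cohomology groups in $\V$, by Lemma~\ref{lm:springer}(b).
Thus $\U$ is closed under $*$.

Given $\lambda$, multiply the objects $\theta_{x_i}^{*n_i}$ attached to $H^0$ in order of increasing slopes.
Then multiply by the objects $\theta_{-x_i}^{*n_i}$ attached to $H^1$, in the same order, and by $\sK_\nu$.
Every filtered object degenerates to its associated graded, so this product lives on $\{\mu\leq\lambda\}$.
Its component at $\lambda$ is a twist of $\Theta_\lambda$.
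The last claim follows by induction, using Lemmas~\ref{lm:finite} and~\ref{lm:springer}(c).
\end{proof}

\begin{thm}\label{thm:K0}
There is a $B_3$-equivariant isomorphism $\cE\simeq K_0(\U)\otimes_\bA\bK$.
It takes $\kappa_\nu$ to $[\sK_\nu]$, and $(v^2-1)u_x$ to $[\theta_x]$ for $x$ primitive.
\end{thm}
\begin{proof}
Define $\tr_m:K_0(\U)\to\mathbf D_m$ by
\[
\tr_m(\nabla_\lambda A)=\sum_{F\in\cT_\lambda(\mathbb F_{q^m})}\frac{\tr(\operatorname{Fr}^m,A_F)}{|\operatorname{Aut}_{\cT_\lambda}F|}\,[F,\nu_\lambda].
\]
Compare \eqref{eq:product} with \eqref{eq:LP}.
The trace formula for stacks \cite{Sun} shows that $\tr_m$ is a ring homomorphism.
By \cite[1.1.2]{La} and Lemma~\ref{lm:springer}(d), an element killed by all $\tr_m$ vanishes in $K_0(\U)\otimes\bK$.

Lemma~\ref{lm:springer}(d) gives a meaning to the class $1_{\pm nx}\in K_0(\U)\otimes\bK$ of the constant sheaf on a semistable stratum.
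Define elements $u_{\pm nx}$ from these by \eqref{eq:exp}.
After clearing denominators, (H2) says that the relations of $\cE$ among these elements and the $[\sK_\nu]$ hold under every $\tr_m$.
So they hold, and we get a homomorphism $\cE\to K_0(\U)\otimes\bK$.

As in the previous proof, a monomial in (H1) has a leading term on a stratum $\lambda$, and its other terms lie on smaller strata.
On $\cT_n$, products of constant sheaves correspond to the permutation representations of $\mathfrak S_n$, which form a basis of the representation ring.
So the leading terms at $\lambda$ form a basis of $K_0(\U_\lambda)\otimes\bK$.
Our map takes a spanning set to a basis, hence is bijective.

Finally, let $F_{(i)}$ denote a sheaf $F$ placed in degree $i$.
By \eqref{eq:per}, we have equalities of framed objects
\[
(F_{(0)}[1],0)=(F_{(1)},-F),\qquad(F_{(1)}[1],0)=(F_{(0)},F).
\]
The shift acts on framings by $-1$.
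By induction $(F_{(i)}[k],0)=(F_{(i+k)},ky)$, where $y=(-1)^{i+k}F$ is the class of this object.
As $\chi(y,y)=0$, translating the framing by $ky$ is multiplication by $\kappa_y^k$.
This is the formula in (H3).
\end{proof}

\section{Rigidity}\label{sec:rigid}

\subsection{Evaluation and coevaluation}
Let $x=(0,1)$, $\theta=\theta_x$ and $\theta'=\theta_{-x}$.
All sheaves in this subsection are torsion, so $w=0$.
By \eqref{eq:product}, $\theta*\theta'$ is given by the scheme of triples $(p,p',a:\cO_p\to\cO_{p'})$.
The open locus $a\neq0$ is $E\times\Gm$, and it maps to the zero object with framing $-x$.
The closed locus $a=0$ is $E\times E$, and it defines an object $\Xi$.
We get a triangle
\begin{equation}\label{eq:tri}
J\xrightarrow{\ \iota\ }\theta*\theta'\longrightarrow\Xi\xrightarrow{\ \partial\ }J[1],\qquad J=R\Gamma_c(E\times\Gm)\otimes\sK_{-x}.
\end{equation}
The same closed locus occurs in the opposite product, which gives a map $r:\theta'*\theta\to\Xi$.

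Put $I=\sK_{-x}\tw{-1}$.
The cycle class of $E\times\{1\}$ gives a map $I\to J$.
Cup product with the Kummer class $\{a\}\in H^1(E\times\Gm,\kk(1))$, followed by the trace, gives a map $J[1]\to I$.
Define
\[
c:I\to J\xrightarrow{\ \iota\ }\theta*\theta',\qquad e:\theta'*\theta\xrightarrow{\ r\ }\Xi\xrightarrow{\ \partial\ }J[1]\to I.
\]

\begin{prop}\label{prop:zigzag}
The composite $z:I*\theta\xrightarrow{c*1}\theta*\theta'*\theta\xrightarrow{1*e}\theta*I$ is an isomorphism.
\end{prop}
\begin{proof}
Let $\mu$ be the type with $H^0$ torsion of length one, $H^1=0$ and $\nu=-x$.
The source and the target of $z$ are both $\nabla_\mu(\pi_!\kk)\tw{-1}$.
The complex $\pi_!\kk$ has two cohomology sheaves, constant of rank one, joined by a nonzero Chern class.
An endomorphism of it therefore acts on both by the same scalar.
So it suffices to show that $z_\mu$ is nonzero on the top cohomology of the stalk at $\cO_p$, where $p$ is the origin.

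Consider the stack of diagrams
\[
0\to\cO_{p_3}\to L\to\cO_{p_1}\to0,\qquad f:L\twoheadrightarrow\cO_{p_2}.
\]
It computes the $\mu$-component of $\theta*(\theta*\theta')$, and it maps to $\cT_1$ by $\ker f$.
Let $W$ be its fibre over $\cO_p$.
The restriction of $f$ to $\cO_{p_3}$ defines a function $a$ on $W$.
Let $W^o$ and $W^c$ be the loci $a\neq0$ and $a=0$.
On $W^o$ we have $p_3=p_2$ and $L=\ker f\oplus\cO_{p_3}$, so $W^o=E\times\Gm^2$.
On $W^c$ we have $p_3=p$ and $p_1=p_2$, so $W^c$ is a vector bundle stack of rank zero over $E\times\Gm^2$.
In both cases the coordinate on $E$ is $p_2$.

After applying $\theta*-$ and taking the stalk, \eqref{eq:tri} becomes the triangle for $W=W^o\sqcup W^c$.
Next, $J*\theta$ is given by the stack of extensions of the acyclic complex $\cO_{p_1}\xrightarrow{\sim}\cO_{p_2}$ by $\cO_{p_3}$.
In such an extension $d^0$ is surjective, which forces $d^1=0$.
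So the fibre of this stack is also $W^c$, and $(1*r)(\iota*1)$ is an isomorphism on $\mu$-components.

Under these identifications, the top cohomology of the stalk of $I*\theta$ maps onto the part of weight $4$ in $H^4_c(W^c)$.
This part is the line spanned by the product $\xi$ of $1\in H^0(E)$ and the top class of $\Gm^2$.
The map $\theta*J[1]\to\theta*I$ is, on top cohomology, integration against $\{a\}$.
Thus we have to show that the number
\[
\int_{W^o}\{a\}\cup\partial\xi=\pm\int_{\operatorname{div}(a)}\xi
\]
is nonzero.
Here $\operatorname{div}(a)$ is the divisor of $a$ on the closure of $W^o$, and the equality is the residue formula for a Kummer class.

The function $a$ is regular, so its divisor is effective.
It is supported where $p_2=p_3=p$, that is, on the fibre $Y$ of $W^c\to E$ over $p$.
This fibre is irreducible of dimension $2$.
The divisor is nonzero: take $L=\cO_p^{\oplus2}$, let $f$ be the second projection, embed $\cO_{p_3}$ by $(1,\epsilon)$, and let $\epsilon$ tend to $0$.
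Hence $\operatorname{div}(a)$ is a positive multiple of $Y$.
Since $\int_Y\xi=1$, we are done.
\end{proof}

\subsection{Duals}
\begin{thm}\label{thm:rigid}
The monoidal category $\U$ is rigid.
The two duals of $\theta_x$ are $\theta_{-x}*\sK_x\tw1$ and $\sK_{-x}*\theta_{-x}\tw1$.
\end{thm}
\begin{proof}
Let first $x=(0,1)$, and put $\theta^\vee=\theta'*I^{-1}$.
The isomorphism $z$ lets us move $I^{-1}$ past $\theta$.
So $c$ and $e$ give maps $\mathbf 1\to\theta*\theta^\vee$ and $\theta^\vee*\theta\to\mathbf 1$, whose zigzag composite on $\theta$ is invertible by Proposition~\ref{prop:zigzag}.
After correcting one of the maps, we may assume that this composite is the identity.
The zigzag composite on $\theta^\vee$ is then a nonzero idempotent.
The complex $\pi_!\kk$ is indecomposable, so this idempotent is the identity.
Thus $\theta^\vee$ is a dual of $\theta$.

Exchanging the two degrees shows that $\theta*\sK_{-x}\tw1$ is a dual of $\theta'$ on the same side.
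Since $\sK_x$ is invertible, $\theta$ and $\theta'$ have duals on both sides, given by the stated formulas.
The action of $B_3$ gives the same for all $\theta_x$.

Let $[G,-]$ be the right adjoint of $G*-$ on $\hU$.
An object $G\in\U$ has the corresponding dual in $\U$ if and only if $[G,\mathbf 1]\in\U$ and the natural map $[G,\mathbf 1]*G'\to[G,G']$ is invertible for all $G'$.
This map is a natural transformation of exact functors of $G$.
So these $G$ form a thick subcategory, which is closed under products and under $\V$.
By Proposition~\ref{prop:U}, it is all of $\U$.
The other side is treated in the same way.
\end{proof}

\section{The t-structure and Schur algebras}\label{sec:t}

We write $\uHom$ for the $\hV$-valued Hom.
For a finite lower set $\Omega$, let $\U_\Omega=\U\cap\Int(\cM_\Omega)$.
Put
\[
\omega_\lambda:\hU_\lambda\to\hV,\qquad\omega_\lambda(A)=\int_{\cT_\lambda}\Sigma_\lambda\otimes A.
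\]

\subsection{Standard objects}
\begin{lm}\label{lm:P}
For each $\lambda$ there is an object $P_\lambda\in\U_{\leq\lambda}$ such that
\[
\uHom(P_\lambda,G)\simeq\int_{\cT_\lambda}\Theta_\lambda\otimes G_\lambda,\qquad G\in\hU.
\]
These objects generate $\U$, and the functors $\omega_\lambda$ are conservative.
\end{lm}
\begin{proof}
The stratum $o$ is open, so $\uHom(\mathbf 1,G)=G_o$.
Apply Lemma~\ref{lm:hexagon} with $\eta=o$.
A hexagon with $H=0$ is a pair of isomorphisms $N^i\simeq M^{i+1}$.
Hence for each $\lambda$ there is a unique type $\lambda'$ for which $(\nabla_{\lambda'}A*\nabla_\lambda B)_o$ can be nonzero.
It has the two degrees exchanged, so that $\cT_{\lambda'}=\cT_\lambda$, and $\lambda\mapsto\lambda'$ is a bijection.
The component in question is $\int A\otimes B$, up to a twist.
Using the filtration of $G$, we get $(\nabla_{\lambda'}\Theta_{\lambda'}*G)_o=\int\Theta_\lambda\otimes G_\lambda$ up to a twist.
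So we can take for $P_\lambda$ a twist of the appropriate dual of $\nabla_{\lambda'}\Theta_{\lambda'}$.

If $\mu$ is maximal in the support of $P_\lambda$, then $P_\lambda\to\nabla_\mu(P_\lambda)_\mu$ is nonzero, so $\mu=\lambda$.
Duality is an exact anti-equivalence of $\U$, so the $P_\lambda$ generate.
If $\omega_\lambda(A)=0$, then $\int\Theta_\lambda\otimes A=0$ by Lemma~\ref{lm:springer}(a).
So $\nabla_\lambda A$ is right orthogonal to all $P_\mu$, and $A=0$.
\end{proof}

A set of compact objects generates a t-structure, whose part $\leq0$ is the closure of the set under colimits and extensions.
We give $\hU$ and $\hU_\Omega$ the t-structures generated by the objects $\V^\heartsuit\otimes P_\lambda$ which they contain.
We give $\hU_\lambda$ the t-structure generated by $\V^\heartsuit\otimes(P_\lambda)_\lambda$.
By Lemmas~\ref{lm:P} and~\ref{lm:springer}(a),
\begin{equation}\label{eq:coaisle}
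A\in\hU_\lambda^{\geq0}\iff\omega_\lambda(A)\in\hV^{\geq0},\qquad
G\in\hU^{\geq0}\iff G_\lambda\in\hU_\lambda^{\geq0}\text{ for all }\lambda.
\end{equation}
In particular the t-structure is $B_3$-invariant, and $\hU_\Omega\to\hU$ is t-exact.
For $G$ in the heart, let $G_\Omega$ be its restriction to $\cM_\Omega$, extended by zero.
By \eqref{eq:coaisle}, the objects $H^0(G_\Omega)$ are subobjects of $G$, with union $G$.
It follows that $\hU_\Omega^\heartsuit$ is a Serre subcategory of $\hU^\heartsuit$, and that each object of $\cC$ lies in one of these.

\begin{lm}\label{lm:stratum}
The functor $\omega_\lambda$ is t-exact.
It identifies the objects of finite length in $\hU_\lambda^\heartsuit$ with modules over $\Ext^*(\Sigma_\lambda,\Sigma_\lambda)$ in $\V^\heartsuit$.
The simple ones are the irreducible representations of $\mathfrak S_\lambda$, tensored with simple objects of $\V^\heartsuit$.
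\end{lm}
\begin{proof}
The functor is left t-exact by \eqref{eq:coaisle}.
Its right adjoint is $V\mapsto V\otimes\Sigma_\lambda$, which is left t-exact by Lemma~\ref{lm:springer}(b).
So $\omega_\lambda$ is t-exact, and it is conservative.
By the Barr--Beck theorem, the heart is the category of comodules over $\int\Sigma_\lambda\otimes\Sigma_\lambda$ in $\hV^\heartsuit$.
The dual of this coalgebra is $\Ext^*(\Sigma_\lambda,\Sigma_\lambda)$, which is non-negatively graded with degree zero part $\kk\mathfrak S_\lambda$.
\end{proof}

\subsection{Simple objects}
Let $\lambda$ be maximal in $\Omega$.
The functor $j^*=(-)_\lambda:\hU_\Omega\to\hU_\lambda$ has the fully faithful right adjoint $j_*=\nabla_\lambda$.
It preserves limits by Lemma~\ref{lm:P}, so it also has a left adjoint.
Let $i_*$ be the inclusion of its kernel $\hU_{\Omega\setminus\lambda}$.
We obtain a recollement, in which the closed stratum $\lambda$ plays the role of the open part.
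By \eqref{eq:coaisle}, our t-structure is the glued one.

By \cite[1.4.26]{BBD}, the simple objects of $\cC$ are the intermediate extensions $S_{\lambda,\rho}$ of the irreducible representations $\rho$ of $\mathfrak S_\lambda$, tensored with simple objects of $\V^\heartsuit$.
Thus $K_0(\cC)$ is a free $\bA$-module with basis $[S_{\lambda,\rho}]$.

Call $G$ \emph{almost compact} if for every $k$ there is a map from a compact object to $G$ with cone in degrees $\leq-k$.

\begin{prop}\label{prop:length}
Objects of $\U$ are bounded, with cohomology in $\cC$.
An object of $\hU_\Omega$ is almost compact if and only if it is bounded above with cohomology in $\cC$.
The map $K_0(\U)\otimes\bK\to K_0(\cC)\otimes\bK$ is bijective.
\end{prop}
\begin{proof}
For $\hU_\Omega$, and likewise for $\hU_\lambda$, the first claim implies the second.
One direction is clear.
For the other, let $G$ lie in degrees $\leq0$ and have cohomology of finite length.
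It is a filtered colimit of compact objects in degrees $\leq0$, and one of them surjects on $H^0(G)$.
We pass to the cone and repeat.

On $\hU_\lambda$ the first claim follows from Lemma~\ref{lm:stratum}, since $\omega_\lambda(\U_\lambda)\subset\V$.
For $\hU_\Omega$ we argue by induction on $|\Omega|$, using the recollement.
It suffices to show that $j_*T$ is bounded with cohomology of finite length, for $T$ simple in $\hU_\lambda^\heartsuit$.
There is a triangle
\[
j_{!*}T\to j_*T\to i_*\tau_{\geq0}\,i^*j_*T.
\]
The functor $i^*j_*$ preserves colimits and compact objects.
By induction it takes the generator $(P_\lambda)_\lambda$ to a bounded object.
So it preserves almost compact objects.
Hence $i^*j_*T$ is bounded above with cohomology of finite length, and the first claim follows.

The map of Grothendieck groups is block triangular, so it suffices to treat $\hU_\lambda$.
Use the objects $\Sigma_\lambda^\rho\otimes\varpi_!\kk$ from the proof of Lemma~\ref{lm:springer}.
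Up to a nonzero scalar, the matrix of their multiplicities is $\bigl[\int\Sigma_\lambda^\rho\otimes\Sigma_\lambda^{\rho'}\bigr]$.
This is the identity plus terms of negative weight, so its determinant is nonzero.
\end{proof}

\subsection{Exactness}
\begin{prop}\label{prop:exact}
The product on $\hU$ is right t-exact, and $H^0(-*-)$ makes $\cC$ a monoidal category.
Multiplication by $\theta_x$ or $\sK_x$ on either side is t-exact and preserves $\cC$.
\end{prop}
\begin{proof}
Let $A\in\U_\lambda$ be a complex of weights $\leq0$.
We claim that multiplication by $\nabla_\lambda A$ on either side is left t-exact.
We treat left multiplication, the other case being symmetric.
By \eqref{eq:coaisle}, it suffices to apply it to $\nabla_\mu B$ with $B\in\hU_\mu^{\geq0}$.
By Lemma~\ref{lm:hexagon}, up to a twist we have
\[
\omega_\eta\bigl((\nabla_\lambda A*\nabla_\mu B)_\eta\bigr)=\int_{\cT_\mu}B\otimes C,\qquad C=y_{2!}(y_1^*A\otimes y_3^*\Sigma_\eta)|_{\cT_\mu}.
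\]
The complex $C$ is spherical, by the rotated form of \eqref{eq:hexagon} and the proof of Proposition~\ref{prop:U}.
It is bounded, because $(y_1,y_2)$ has unipotent relative automorphism groups and $A$ is compact.
It has weights $\leq0$ by Deligne's theorem, in the form of \cite{Sun}.
So $C$ is a finite extension of objects $V\otimes\Sigma_\mu^\rho$ with $V\in\V^{\geq0}$.
Hence $\int B\otimes C\in\hV^{\geq0}$, which proves the claim.

The claim applies to $\theta_x$ and $\sK_x$, and to their duals by Theorem~\ref{thm:rigid}.
Multiplication by these objects is thus left t-exact and has a left t-exact right adjoint.
So it is t-exact.
The right adjoint of $P_\lambda*-$ is a twist of $\nabla_{\lambda'}\Theta_{\lambda'}*-$, so $P_\lambda*-$ is right t-exact.
As the $P_\lambda$ generate $\hU^{\leq0}$, the product is right t-exact.
It therefore preserves almost compact objects.
The unit $\mathbf 1=P_o$ lies in $\cC$, and we conclude by Proposition~\ref{prop:length}.
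\end{proof}

\subsection{Schur algebras}\label{ss:schur}
Let $\cC^+\subset\cC$ consist of the objects supported on types with $H^1=0$ and $\nu=0$.
These types form a lower set, so $\cC^+$ is a Serre subcategory.
A finite lower set $\Omega$ of such types of class $\alpha$ is the same as an open finite union of strata $X\subset\Coh_\alpha$.
By Lemma~\ref{lm:formal}, $\hU_\Omega$ is a full subcategory of $\D(X)$.

Choose a finite set of sequences $\ba$ as in Proposition~\ref{prop:flag}(b), or any larger finite set, and put $L=\bigoplus L_\ba|_X$.
The \emph{Schur algebra} of $X$ is the convolution algebra
\[
\mathcal S_X=\bigoplus_{\ba,\ba'}H_*^{BM}(\mathcal F_\ba|_X\times_X\mathcal F_{\ba'}|_X)=\Ext^*(L,L),
\]
computed over $\overline{\mathbb F}_q$.
For $\alpha=(0,n)$ and all compositions $\ba$, this is the $\ell$-adic version of the algebra $\mathcal S_n^E$ of \cite{MM}.
By a module we mean a module in $\V^\heartsuit$.
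It is thus finite-dimensional and graded, with a compatible Frobenius action whose weights equal the degrees.

\begin{prop}\label{prop:schur}
The functor $\omega_L=\int_XL\otimes-$ identifies $\cC\cap\hU_\Omega$ with the category of $\mathcal S_X$-modules.
The category $\cC^+$ is closed under $*$, this product is exact, and $K_0(\cC^+)\otimes\bK=\cE^+$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:flag}(a), the components of $L_\ba$ are finite extensions of objects $V\otimes\Sigma_\lambda^\rho$ with $V\in\V^\heartsuit$.
The same holds for the Verdier dual $\mathbb DL_\ba$, which is a twist of $L_\ba$.
By \eqref{eq:coaisle} and Lemma~\ref{lm:springer}(b), both $\omega_L$ and its right adjoint $V\mapsto V\otimes\mathbb DL$ are left t-exact, and $\omega_L(\mathbb DL)\in\hV^\heartsuit$.
So $\omega_L$ is t-exact.
It is conservative by Proposition~\ref{prop:flag}(b) and Lemma~\ref{lm:P}.
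By the Barr--Beck theorem, the heart is the category of comodules over $\omega_L(\mathbb DL)$, whose dual is $\mathcal S_X$.

Let $G,G'\in\cC^+$.
By \eqref{eq:product}, $G*G'$ is a twist of $\ind(G\boxtimes G')$.
By \eqref{eq:mackey}, $\omega_{L_\ba}(G*G')$ is a finite extension of twists of the objects $\omega_{L_{\ba'}}(G)\otimes\omega_{L_{\ba''}}(G')$.
These lie in $\V^\heartsuit$, so $G*G'\in\cC^+$.
In particular the product is exact on $\cC^+$.
The last claim follows from the triangularity in the proofs of Theorem~\ref{thm:K0} and Proposition~\ref{prop:length}.
\end{proof}

Propositions~\ref{prop:length}, \ref{prop:exact} and~\ref{prop:schur} prove Theorem~\ref{B}.

\subsection{The basis}\label{ss:basis}
\begin{proof}[Proof of Theorem~\ref{C}]
Put $\mathbf B=\{[S_{\lambda,\rho}]\}$.
It is a basis of $\cE$ by Theorem~\ref{thm:K0} and Proposition~\ref{prop:length}.
An element $g\in B_3$ preserves the t-structure and intertwines $\omega_\lambda$ with $\omega_{g\lambda}$.
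So it permutes $\mathbf B$.

Multiplication by $\theta_x$ is exact on $\cC$, so it induces an endomorphism of $K_0(\cC)$.
On the image of $K_0(\U)$, and hence everywhere, this is multiplication by $(v^2-1)u_x$.
Its matrix coefficients count composition factors.
They are therefore sums of classes $v^a(-q_1)^b$ of simple objects of $\V^\heartsuit$.
The same argument applies to the exact product on $g(\cC^+)$.
\end{proof}

\begin{rmq}\label{rmq:inexact}
Let $x=(0,1)$, and let $b_{\pm x}\in\mathbf B$ correspond to the strata of $\theta_{\pm x}$.
Then $[\theta_{\pm x}]=(1-q_1)(1-q_2)\,b_{\pm x}$.
The triangle \eqref{eq:tri} and its analogue for the opposite product give
\[
[b_x,b_{-x}]=\frac{(q_1q_2-1)(\kappa_{-x}-\kappa_x)}{(1-q_1)(1-q_2)}.
\]
The elements $\kappa_{\pm x}$ belong to $\mathbf B$, and their coefficients do not lie in $\bA$.
So the product on $\cC$ is not exact.
This is why the ring structure of the whole algebra is read off from $\U$ rather than from $\cC$.
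\end{rmq}

\begin{thebibliography}{BBD}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne. Faisceaux pervers. \emph{Ast\'erisque}, 100, 1982.

\bibitem[Be]{Be} R.~Bezrukavnikov. Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone. \emph{Represent. Theory}, 7:1--18, 2003.

\bibitem[BLM]{BLM} R.~Bezrukavnikov, I.~Losev, X.~Ma. On the elliptic Hall category. arXiv:2610.33992.

\bibitem[Br]{Br} T.~Bridgeland. Quantum groups via Hall algebras of complexes. \emph{Ann. of Math.}, 177:739--759, 2013.

\bibitem[BS]{BS} I.~Burban, O.~Schiffmann. On the Hall algebra of an elliptic curve, I. \emph{Duke Math. J.}, 161:1171--1231, 2012.

\bibitem[DK]{DK} T.~Dyckerhoff, M.~Kapranov. \emph{Higher Segal spaces}. Lecture Notes in Math. 2244, Springer, 2019.

\bibitem[FLX]{FLX} J.~Fang, Y.~Lan, J.~Xiao. Sheaf realization of Bridgeland's Hall algebra of Dynkin type. arXiv:2303.04993.

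\bibitem[GN]{GN} E.~Gorsky, A.~Negu\c t. The trace of the affine Hecke category. \emph{Proc. Lond. Math. Soc.}, 126, 2023.

\bibitem[Go]{Go} M.~Gorsky. Semi-derived Hall algebras and tilting invariance of Bridgeland--Hall algebras. arXiv:1303.5879.

\bibitem[HM]{HM} C.~Heyer, L.~Mann. 6-functor formalisms and smooth representations. arXiv:2410.13038.

\bibitem[KL]{KL} M.~Khovanov, A.~Lauda. A diagrammatic approach to categorification of quantum groups I. \emph{Represent. Theory}, 13:309--347, 2009.

\bibitem[La]{La} G.~Laumon. Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil. \emph{Publ. Math. IH\'ES}, 65:131--210, 1987.

\bibitem[LP]{LP} M.~Lu, L.~Peng. Semi-derived Ringel--Hall algebras and Drinfeld double. \emph{Adv. Math.}, 383, 2021. arXiv:1608.03106.

\bibitem[LZ]{LZ} Y.~Liu, W.~Zheng. Enhanced six operations and base change theorem for higher Artin stacks. arXiv:1211.5948.

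\bibitem[Mi]{Mi} K.~Miki. A $(q,\gamma)$ analog of the $W_{1+\infty}$ algebra. \emph{J. Math. Phys.}, 48:123520, 2007.

\bibitem[MM]{MM} R.~Maksimau, A.~Minets. KLR and Schur algebras for curves and semi-cuspidal representations. arXiv:2010.01419.

\bibitem[MS]{MS} Y.~Mousaaid, A.~Savage. Categorification of the elliptic Hall algebra. arXiv:2104.07530.

\bibitem[PS]{PS} M.~Porta, F.~Sala. Two-dimensional categorified Hall algebras. arXiv:1903.07253.

\bibitem[Qin]{Qin} F.~Qin. Quantum groups via cyclic quiver varieties I. \emph{Compos. Math.}, 152:299--326, 2016.

\bibitem[Ro]{Ro} R.~Rouquier. 2-Kac--Moody algebras. arXiv:0812.5023.

\bibitem[S1]{S1} O.~Schiffmann. On the Hall algebra of an elliptic curve, II. \emph{Duke Math. J.}, 161:1711--1750, 2012.

\bibitem[S2]{S2} O.~Schiffmann. Drinfeld realization of the elliptic Hall algebra. \emph{J. Algebraic Combin.}, 35:237--262, 2012.

\bibitem[ST]{ST} P.~Seidel, R.~Thomas. Braid group actions on derived categories of coherent sheaves. \emph{Duke Math. J.}, 108:37--108, 2001.

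\bibitem[Sun]{Sun} S.~Sun. $L$-series of Artin stacks over finite fields. \emph{Algebra Number Theory}, 6:47--122, 2012.

\bibitem[SV]{SV} O.~Schiffmann, E.~Vasserot. The elliptic Hall algebra and the K-theory of the Hilbert scheme of $\mathbb A^2$. \emph{Duke Math. J.}, 162:279--366, 2013.

\bibitem[SVV]{SVV} P.~Shan, M.~Varagnolo, E.~Vasserot. Coherent categorification of quantum loop algebras: the $SL(2)$ case. arXiv:1912.03325.

\bibitem[SY]{SY} O.~Schiffmann, F.~Yang. KLR-Schur algebra of coherent sheaves on the projective line: tilting and PBW bases. arXiv:2603.01265.

\bibitem[To]{To} B.~To\"en. Derived Hall algebras. \emph{Duke Math. J.}, 135:587--615, 2006.

\bibitem[VV]{VV} M.~Varagnolo, E.~Vasserot. Canonical bases and KLR-algebras. \emph{J. Reine Angew. Math.}, 659:67--100, 2011.

\bibitem[Yu]{Yu} J.~Yuan. Eisenstein sheaves, Hall categories, and canonical bases. arXiv:2612.17021.

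\bibitem[Zh]{Zh} Y.~Zhao. A categorical quantum toroidal action on Hilbert schemes. arXiv:2009.11267.

\end{thebibliography}

\end{document}
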